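\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pf}{\mathrm{perf}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Kervaire elements in the $E(2)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $E(2)$-local sphere at the prime $2$ has an element of order two and Kervaire invariant one in every sufficiently large dimension of the form $2^k-2$. The Kervaire elements in these dimensions therefore cannot be excluded by divided congruences, or by any differential in the Adams spectral sequence based on elliptic homology. The proof compares this spectral sequence with the spherical Witt vectors of perfected Lubin-Tate space, and it realises many other $\beta$-elements as well.
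\end{abstract}

\maketitle

\section{Introduction}

We work at the prime $2$. The $2$-line of the Adams-Novikov spectral sequence
\[ \Ext^{i,t}[\BP]:=\Ext^{i,t}_{\BP_*\BP}(\BP_*,\BP_*)\Rightarrow \pi_{t-i}S^0 \]
contains the Kervaire elements $\beta_{2^n,2^n}\in\Ext^{2,2^{n+2}}[\BP]$. By a theorem of W.~Browder \cite{Br}, a framed manifold of dimension $2^{n+2}-2$ has Kervaire invariant one exactly when its class on the $2$-line involves $\beta_{2^n,2^n}$, see \cite[section 4.2]{HN}.

The $2$-line can be read off at chromatic height two. If $E$ is elliptic homology, or any other Landweber exact theory of height two, then the spectral sequence
\begin{equation}\label{ss}
\Ext^{i,t}[E]:=\Ext^{i,t}_{E_*E}(E_*,E_*)\Rightarrow\pi_{t-i}L_2S^0
\end{equation}
computes the homotopy of the $E(2)$-local sphere, and $\Ext^2[\BP]\to\Ext^2[E]$ is injective. The f-invariant of G.~Laures \cite{L1}, \cite{L2} embeds $\Ext^2[E]$ into a group defined by divided congruences of modular forms. J.~Hornbostel and N.~Naumann \cite{HN} determined the divided congruence belonging to $\beta_{2^n,2^n}$ and so restated the Kervaire invariant one problem in arithmetic terms. This raises the question whether the problem can also be decided at height two.

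The problem has since been solved by other means. M.~Hill, M.~Hopkins and D.~Ravenel \cite{HHR} excluded Kervaire invariant one for $n\ge 6$, and W.~Lin, G.~Wang and Z.~Xu \cite{LWX} showed that it occurs in dimension $126$. The proof in \cite{HHR} uses an action of $C_8$ on a formal group of height four. Its detection theorem fails for $C_2$ and $C_4$, but the $E(2)$-local sphere carries much more information than the fixed points of finite groups do.

The purpose of this paper is to show that this information does not suffice.
\begin{quote}
{\em For all sufficiently large $n$, the class $\beta_{2^n,2^n}$ survives in} (\ref{ss}) {\em and detects an element of order two in $\pi_{2^{n+2}-2}L_2S^0$} (Theorem \ref{kervaire}).
\end{quote}
More generally, we prove that $\beta_{s2^n,j}$ survives in (\ref{ss}) if $4\mid j$, $j\le(9/8-\epsilon)2^n$ and $n$ is large, uniformly in the odd integer $s$. This covers the family $\beta_{s2^n,2^n}$ studied in \cite{HN}. For each fixed $s$ we reach $j\le(3/2-\epsilon)2^n$, and the classes are only defined for $j\le(3/2)2^n$ (Theorem \ref{beta}). We do not obtain an explicit lower bound for $n$, and we leave height three open (Remark \ref{three}).

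The initial term of (\ref{ss}) at the prime $2$ was studied in \cite{SW}, and the $K(1)$-localisation of the $K(2)$-local sphere was determined in \cite{BGH}. The self map constructed in \cite{BHHM} realises families of $\beta$-elements with $j=4$ in the sphere itself. The periodicity theorem \cite{HoS} does the same for any fixed $j$ divisible by $4$ and large $n$. By \cite{HHR}, no argument valid in the sphere can reach $\beta_{2^n,2^n}$. In a different direction, W.~Lin \cite{Li} has shown that the classical Adams differentials on the Kervaire classes have unbounded length.

The individual sections are organised as follows.

In section \ref{construction} we recall the $\beta$-elements and construct a map which carries the spherical Witt vectors of the perfection of $\pi_*R/2$ to highly divisible suspensions of $R/2$, for an even $E_\infty$-ring $R$ (Theorem \ref{comparison}). This is a coherent form of the principle, familiar from \cite{HoS}, that passing to high $2^m$-th powers removes obstructions. Spherical Witt vectors are due to J.~Lurie \cite{Lu}, and B.~Antieau \cite{An} has applied them to cochain algebras. Ultraproducts were brought into chromatic homotopy theory in \cite{BSS}, where the prime varies. Here it is the exponent $m$ that varies.

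In section \ref{computations} we study the obstructions that remain. They depend only on Lubin-Tate space modulo $2$, on which the centre of the stabiliser group acts trivially. The quotient group has dimension three. A trace argument in the manner of J.~Tate \cite{T} shows that, after perfection, its higher cohomology is killed by arbitrarily small powers of $v_1$ (Proposition \ref{almost}). This leaves two obstructions, which we treat in a universal example and by duality.

In section \ref{results} we combine these results and draw the consequences for the Kervaire invariant.

\section{The construction of the comparison map}\label{construction}

In section \ref{betas} we reduce the survival of $\beta$-elements to a statement about a Hurewicz map. Section \ref{witt} sets up an obstruction theory for perfect rings, which section \ref{ultra} relates to ring spectra. All spectra are $2$-local, and $X/2$ is the smash product of $X$ with the Moore spectrum $S^0/2$.

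\subsection{Beta-elements in the $E(2)$-local sphere}\label{betas}

The spectral sequence (\ref{ss}) does not depend on the choice of $E$, cf.\ \cite{HS}. From now on $E$ is the Lubin-Tate theory of the Honda formal group $F$ of height two over $\F_4$. Thus
\[ E_*=W(\F_4)[[u_1]][u^{\pm1}],\qquad v_1=u_1u^{-1},\quad v_2=u^{-3}, \]
and $G:=\mathrm{Aut}(F)\rtimes\mathrm{Gal}(\F_4/\F_2)$ acts on $E_*$. We put $O:=E_*/2$ and call $O_t:=E_{2t}/2$ its part of {\em weight} $t$. The element $v:=v_1\in O_1$ is invariant.

Let $M$ be the cofibre of $L_2S^0/2\to L_1S^0/2$. Then $E_*M=O[v^{-1}]/O$, and the primitives of this comodule are the $G$-invariants. An invariant $\xi$ of weight $t$ defines
\[ \beta(\xi):=\delta'\delta(\xi)\in\Ext^{2,2t}[E], \]
where $\delta$ and $\delta'$ are the boundary maps of
\[ 0\to O\to O[v^{-1}]\to O[v^{-1}]/O\to0,\qquad 0\to E_*\stackrel{2}{\to}E_*\to O\to0. \]
We call $\xi$ {\em spherical} if it lies in the image of $\pi_*M\to E_*M$.

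\begin{prop}\label{boundary}
Let $\xi$ be spherical of weight $t$. Then $v^4\xi$ is spherical, and $\beta(\xi)$ is a permanent cycle in (\ref{ss}), represented by an element of $\pi_{2t-2}L_2S^0$ which is killed by $2$.
\end{prop}

\begin{proof}
The Adams self map of $S^0/2$ induces a self map of $M$ which acts on $E_*M$ by $v^4$. The two exact sequences above are the $E$-homology of cofibre sequences with boundary maps $M\to\Sigma L_2S^0/2$ and $L_2S^0/2\to\Sigma L_2S^0$. Apply the geometric boundary theorem \cite[Theorem 2.3.4]{R1} to both. The image of the second boundary map on homotopy groups is killed by $2$.
\end{proof}

By \cite[section 5]{MRW} or \cite[Theorem 5.2.13]{R1}, the element
\[ x_2=v_2^4+v_1^3v_2^3+v_1^4v_2^{-2}v_3^2+v_1^5v_3\in v_2^{-1}\BP_*/2 \]
is invariant modulo $v_1^6$. Its image $x\in O_{12}$ is therefore a unit with
\begin{equation}\label{six}
gx\equiv x \pmod{v^6}\quad\mbox{for all }g\in G.
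\end{equation}
For $n\ge2$, odd $s\ge1$ and $1\le j\le3\cdot2^{n-1}$ we put
\[ \beta_{s2^n,j}:=\beta\big(x^{s2^{n-2}}/v^j\big). \]
This is the image of the class of the same name in $\Ext^2[\BP]$ whenever the latter is defined, in particular for $j\le2^n$. Those classes are non-zero \cite{Sh}, and $\Ext^2[\BP]\to\Ext^2[E]$ is injective \cite[proof of 4.3.2]{L2}.

The Kervaire elements come from the Frobenius powers of $x/v^4$. By (\ref{six}), this is $v^2$ times the invariant $x/v^6$. We will use the spare factor $v^2$ to kill obstructions. It is available only because $v_2$ has been inverted.

\subsection{Spherical Witt vectors}\label{witt}

Let $B$ be a perfect $\F_2$-algebra. By \cite[Example 5.2.7]{Lu} and \cite[section 2.1]{BSY} there is a connective $2$-complete $E_\infty$-ring $\W(B)$, functorial in $B$, with the following properties. Its mod $2$ homology is $B$, concentrated in degree zero, and this characterises it. We have $\pi_0\W(B)=W(B)$. For every connective $2$-complete $E_\infty$-ring $R$, the natural map
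\begin{equation}\label{adj}
\mathrm{Map}_{E_\infty}(\W(B),R)\longrightarrow\mathrm{Hom}(B,(\pi_0R)/2)
\end{equation}
is an equivalence. As a spectrum, $\W(B)$ is a completed sum of copies of $S^0$. Hence $T(B):=\W(B)/2$ satisfies
\[ \pi_kT(B)=\pi_k(S^0/2)\otimes W(B), \]
naturally in $B$. For $k=0,1,2$ these groups are $B$, $B$ and $W(B)/4$.

For an inclusion $B\subseteq B'$ of perfect rings, let $T(B',B)$ be the cofibre of $T(B)\to T(B')$. The group $W(B')/W(B)$ is torsion free, with reduction $B'/B$. Therefore $\pi_0T(B',B)=B'/B$, and
\begin{equation}\label{filt}
\pi_kT(B',B)=\pi_k(S^0/2)\otimes W(B')/W(B)
\end{equation}
has a natural finite filtration by $W(B)$-submodules with quotients $B'/B$.

Let $Y^\bullet$ be a cosimplicial connective spectrum and $\xi\in\HH^i(\pi_0Y^\bullet)$. A {\em $k$-lift} of $\xi$ is a preimage under
\[ \pi_{-i}\Tot\,\tau_{\le k}Y^\bullet\longrightarrow\pi_{-i}\Tot\,\tau_{\le0}Y^\bullet=\HH^i(\pi_0Y^\bullet). \]
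The Postnikov fibre sequence attaches to every $(k-1)$-lift an obstruction in
\begin{equation}\label{obs}
\HH^{i+k+1}(\pi_kY^\bullet),
\end{equation}
which vanishes if and only if that lift extends to a $k$-lift. Lifts and obstructions are natural for maps of cosimplicial spectra. We will use two kinds of self maps of $T(B^\bullet)$ and $T(B'^\bullet,B^\bullet)$.

i) For $b\in\HH^0(B^\bullet)$ we can multiply by the Teichm\"uller lift $[b]$, because $\W(B^\bullet)$ is an algebra over the constant cosimplicial ring $\W(\HH^0(B^\bullet))$.

ii) Suppose that the rings are graded by a $\Z[1/2]$-module $\Lambda$. The grading is a ring map $B\to B[\Lambda]$, and $\W(B[\Lambda])$ is the completion of $\W(B)\wedge\Sigma^\infty_+\Lambda$. Projection to the summand $\lambda$ gives a natural self map $e_\lambda$ of the spectrum $\W(B)$. For homogeneous $b$, it fixes $[b]$ if $b$ has degree $\lambda$ and kills $[b]$ otherwise. So the homotopy groups of $T(B)$ and $T(B',B)$ are graded, and $e_\lambda$ induces the projection to degree $\lambda$. If $\xi$ has degree $\lambda$, we may apply $e_\lambda$ to a lift of $\xi$ and so arrange that its obstruction has degree $\lambda$.

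\subsection{Perfection and ultraproducts}\label{ultra}

We write $A^\pf$ for the colimit of an $\F_2$-algebra $A$ along Frobenius. If $A$ is graded by $\Z^r$, then $A^\pf$ is graded by $\Lambda:=\Z[1/2]^r$.

Fix a non-principal ultrafilter $\U$ on $\mathbb N$. The ultraproduct of a sequence of spectra is
\[ \prod\nolimits_\U X_m:=\mathop{\mathrm{colim}}_{I\in\U}\prod_{m\in I}X_m. \]
This functor is exact, ignores finitely many terms, and commutes with taking homotopy groups.

\begin{theorem}\label{comparison}
Let $J$ be a small category, $R$ a $J$-diagram of $E_\infty$-rings whose homotopy is even and torsion free, and $A$ a $J$-diagram of $\Z^r$-graded $\F_2$-algebras. For each $m$, let $d_m:\Z^r\to\Z$ be a homomorphism and $\rho_m:A\to(\pi_*R)/2$ a natural ring map taking degree $\lambda$ to degree $2d_m(\lambda)$. Then for every $\lambda\in\Lambda$ there is a map of $J$-diagrams of spectra
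\[ T(A^\pf)\longrightarrow\prod\nolimits_\U\Sigma^{-2^{m+1}d_m(\lambda)}R/2 \]
which on $\pi_0$ sends an element $f^{1/2^k}$ of degree $\lambda$, with $f\in A$, to $(\rho_m(f)^{2^{m-k}})_m$.
\end{theorem}

\begin{proof}
We first assemble the suspensions for all $\lambda$ into an $E_\infty$-ring. Let $P$ be the $\infty$-groupoid of $2$-local spheres of even dimension, each equipped with a generator of its $\Z_{(2)}$-homology. The smash product makes $P$ a Picard groupoid, since the symmetry of even spheres preserves orientations. Regarded as a connective spectrum, it has
\[ \pi_0P=2\Z,\qquad\pi_1P=0,\qquad\pi_kP=\pi_{k-1}S^0\quad(k\ge2). \]
The higher homotopy groups are finite $2$-groups, so the same holds for $P^\U:=\prod_\U P$. Thus $\tau_{\ge1}P^\U$ is $2$-complete. As $2$ is invertible on $\Lambda$, we get $[H\Lambda,\Sigma\tau_{\ge1}P^\U]=0$. Consequently the homomorphism
\[ \Lambda\longrightarrow\pi_0P^\U,\qquad\lambda\mapsto(-2^{m+1}d_m(\lambda))_m \]
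lifts to a map of spectra $H\Lambda\to P^\U$.

Let $\mathcal C:=\mathrm{colim}_{I\in\U}\prod_I\mathrm{Sp}_{(2)}$, a stable symmetric monoidal $\infty$-category. Our lift gives a symmetric monoidal functor $\sigma:\Lambda\to\mathcal C$ from the discrete category $\Lambda$. The functor $\prod_\U:\mathcal C\to\mathrm{Sp}$ is the mapping spectrum out of the unit and so is lax symmetric monoidal. Regarding $R$ as a constant sequence, we see that $\lambda\mapsto\prod_\U(\sigma(\lambda)\wedge R)$ is lax symmetric monoidal, naturally in $R$. Hence
\[ R':=\bigoplus_{\lambda\in\Lambda}\prod\nolimits_\U\Sigma^{-2^{m+1}d_m(\lambda)}R \]
is a $J$-diagram of $E_\infty$-rings. The structure maps of $\sigma$ preserve orientations, so the product on $\pi_0R'$ is induced termwise by that of $\pi_*R$.

Let $R''$ be the $2$-completion of $\tau_{\ge0}R'$. Since $\pi_*R'$ is even and torsion free, $(\pi_0R'')/2=(\pi_0R')/2$. Frobenius is a ring map, so the formula in the theorem defines a natural ring map $A^\pf\to(\pi_0R'')/2$. By (\ref{adj}) it lifts to a map of $J$-diagrams $\W(A^\pf)\to R''$. Now smash with $S^0/2$, compose with $R''/2\simeq(\tau_{\ge0}R')/2\to R'/2$, and project to the summand $\lambda$.
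\end{proof}

\section{Cohomological computations}\label{computations}

For a class in $\HH^0$, the obstructions (\ref{obs}) lie in cohomological degrees $2,3,4,\ldots$. In section \ref{centre} we dispose of the degrees $\ge4$, and of degree $3$ in positive weight. In section \ref{additive} we treat the degrees $2$ and $3$ in a universal example.

\subsection{The stabiliser group modulo its centre}\label{centre}

The central subgroup $\Z_2^*\subseteq G$ acts on each $E_{2t}$ through scalars in $\Z_2^*$, and hence trivially on $O$. We put $\Gamma:=G/\Z_2^*$, a compact $2$-adic Lie group of dimension three.

The group $\Gamma$ acts faithfully on $O_0=\F_4[[u_1]]$. Indeed, an element of $G$ which acts trivially lies in $\mathrm{Aut}(F)$ and lifts to an automorphism of the universal deformation over $O_0$. The generic fibre of that deformation has height one, so its endomorphism ring is $\Z_2$.

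Fix an open normal torsion free pro-$2$ subgroup $U\subseteq\Gamma$ inside the image of $\mathrm{Aut}(F)$. By \cite{La} and \cite{Se1}, $U$ is a Poincar\'e group of dimension three. Thus $\HH^*(U,\F_2)$ is finite, and for any discrete $U$-module $N$ over $\F_2$ we have $\HH^i(U,N)=0$ for $i>3$, while $\HH^3(U,N)$ is isomorphic to the coinvariants of $N$.

In this subsection, a {\em module} is an $O^\pf$-module with a discrete semilinear action of $\Gamma$. The invariant elements $v^\epsilon$, for $0<\epsilon\in\Z[1/2]$, act on its cohomology. We call a group of cohomology classes {\em almost zero} if all $v^\epsilon$ kill it. This property is stable under extensions.

\begin{prop}\label{almost}
Let $N$ be a module. Then $\HH^i(\Gamma,N)$ is almost zero for $i\ge4$, and the corestriction $\HH^3(U,N)\to\HH^3(\Gamma,N)$ has almost zero cokernel.
\end{prop}

\begin{proof}
First let $H\subseteq\Gamma$ be finite. It acts faithfully on the domain $O_0$, so some $f\in O_0$ has non-zero trace $h=\mathrm{tr}_H(f)$. Given $\epsilon$, the element $h^{1/2^k}=\mathrm{tr}_H(f^{1/2^k})$ divides $v^\epsilon$ in $O^\pf$ for large $k$, and the quotient is $H$-invariant. Hence $v^\epsilon$ is a trace. It follows that $\HH^i(H,N)$ is almost zero for $i>0$.

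Next let $X$ be a profinite $\Gamma$-set with finite stabilisers, and let $C(X,N)$ be the module of locally constant functions. Then $\HH^i(\Gamma,C(X,N))$ is a module over the Boolean ring $C(X/\Gamma,\F_2)$. Cohomology commutes with filtered colimits, so its stalk at an orbit $\Gamma/H$ is
\[ \HH^i(\Gamma,C(\Gamma/H,N))=\HH^i(H,N). \]
Therefore $\HH^i(\Gamma,C(X,N))$ is almost zero for $i>0$.

We now use Serre's tensor power construction, cf.\ \cite{Se2}. The minimal injective resolution $I$ of the $U$-module $\F_2$ has length three, and its terms are finite sums of copies of $C(U,\F_2)$. Put $r:=[\Gamma:U]$. A choice of coset representatives $g_1,\ldots,g_r$ embeds $\Gamma$ into $U\wr\Sigma_r$ and sends $g\in U$ to $(g_i^{-1}gg_i)_i\in U^r$. This makes $I^{\otimes r}$ a resolution of $\F_2$ by discrete $\Gamma$-modules, of length $3r$. Each of its terms has the form $C(X,\F_2)$, where $X$ is a profinite $\Gamma$-set on which $U$ acts freely. Tensoring with $N$ and applying the previous paragraph, we find that $\HH^i(\Gamma,N)$ is almost zero for $i>3r$.

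Finally, let $N'$ be the kernel of $N\otimes\F_2[\Gamma/U]\to N$. This is again a module, and Shapiro's lemma gives exact sequences
\[ \HH^i(U,N)\stackrel{\mathrm{cor}}{\longrightarrow}\HH^i(\Gamma,N)\longrightarrow\HH^{i+1}(\Gamma,N'). \]
The first assertion follows by descending induction on $i$, for all modules at once. The case $i=3$ then gives the second.
\end{proof}

For an algebra $A$ over $\F_2[v]$ without $v$-torsion we write
\[ Q(A):=A^\pf[v^{-1}]/A^\pf. \]
This is the colimit of $A[v^{-1}]/A$ along Frobenius.

\begin{prop}\label{top}
For every weight $t>0$, the group $\HH^3(\Gamma,Q(O))_t$ is almost zero.
\end{prop}

\begin{proof}
By Proposition \ref{almost} it suffices to prove $\HH^3(U,Q(O)_t)=0$. Put $N_k:=(O[v^{-1}]/O)_k$. As $Q(O)_t$ is the colimit of the $N_{2^mt}$, it is enough to show that $N_k$ has no non-zero $U$-invariant functional when $k$ is large.

Let $\Omega:=O_0\,du_1$. The residue, followed by the trace from $\F_4$ to $\F_2$, gives an equivariant isomorphism
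\[ O_{-k}\otimes_{O_0}\Omega\simeq\mathrm{Hom}(N_k,\F_2). \]
If $\phi$ is a non-zero invariant on the left, then $v^k\phi\in\Omega$ is a non-zero invariant form which vanishes to order at least $k$.

We claim that all non-zero $U$-invariant forms vanish to the same order. Otherwise a quotient of two of them would be an invariant $f\in\F_4((u_1))$ of positive valuation. The infinite group $U$ would then act faithfully on the finite extension $\F_4((u_1))$ of $\F_4((f))$, fixing the base field, which is impossible. The claim bounds $k$.
\end{proof}

\subsection{The additive group}\label{additive}

We consider the universal element $w$ which is invariant modulo an invariant element $a$. Define perfect rings
\begin{align*}
Z^n&:=\big(\F_2[z_{ij}\mid0\le i,j\le n]/(z_{ij}+z_{jk}+z_{ik})\big)^\pf,\\
D^n&:=\big(Z^n[a,w_0,\ldots,w_n]/(w_i+w_j+az_{ij})\big)^\pf.
\end{align*}
They form cosimplicial rings $Z^\bullet\subseteq D^\bullet$, the structure maps acting on the indices. Note that $D^n$ is the perfected polynomial ring on $a,w_0,z_{01},\ldots,z_{0n}$.

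The complex $Z^\bullet$ is the perfected cobar complex of the additive group. By \cite[section 4]{CPSK} and passage to the colimit,
\[ \HH^*(Z^\bullet)=\F_2[\lambda_i\mid i\in\Z], \]
where $\lambda_i\in\HH^1$ is the class of $z_{01}^{2^i}$. We give $z_{ij}$ weight one, so that $\lambda_i$ has weight $2^i$.

\begin{prop}\label{universal}
Let $c\in\Z[1/2]$ with $0<c\le1$. Then the class $w_0/a^c\in\HH^0(D^\bullet[a^{-1}]/D^\bullet)$ has a $1$-lift in $T(D^\bullet[a^{-1}],D^\bullet)$. If $c\le3/4$, it has a $2$-lift.
\end{prop}

\begin{proof}
We first show that $\lambda_0$ has a $1$-lift in $T(Z^\bullet)$. The obstruction lies in $\HH^3(Z^\bullet)$. For $q=2^r$, evaluation on points maps $Z^\bullet$ to the ring $C^\bullet$ of $\F_q$-valued cochains on the finite additive group $\F_q$. Any $r$ consecutive $\lambda_i$ map to polynomial generators of $\HH^*(C^\bullet)$, so these maps are jointly injective on cohomology. It therefore suffices to show that the obstruction vanishes in each $\HH^3(C^\bullet)$. Since $T$ preserves finite products,
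\[ \Tot\,\tau_{\le1}T(C^\bullet)=\big(\tau_{\le1}T(\F_q)\big)^{B\F_q}. \]
The spectrum $T(\F_q)$ is a sum of $r$ Moore spectra, and the first $k$-invariant of $S^0/2$ is $\mathrm{Sq}^2$. This operation vanishes on classes of degree one in the cohomology of a space, as required.

Choose a $1$-lift of $\lambda_0$ whose obstruction $o\in\HH^4(W(Z^\bullet)/4)$ has weight one. In weight one, the groups $\HH^3(Z^\bullet)$ and $\HH^4(Z^\bullet)$ have the bases
\begin{equation}\label{bases}
\{\lambda_{-1}\lambda_{-2}^2\}\qquad\mbox{and}\qquad\{\lambda_{-2}^4,\ \lambda_{-1}\lambda_{-2}\lambda_{-3}^2\}.
\end{equation}
The Bockstein $b$ of $W(Z^\bullet)/4$ is a derivation of $\HH^*(Z^\bullet)$. From $[f]+[g]-[f+g]\equiv2[(fg)^{1/2}]$ mod $4$ we get $b\lambda_i=\lambda_{i-1}^2$, and hence
\[ b(\lambda_{-1}\lambda_{-2}^2)=\lambda_{-2}^4,\qquad
b(\lambda_{-1}\lambda_{-2}\lambda_{-3}^2)=\lambda_{-2}^3\lambda_{-3}^2+\lambda_{-1}\lambda_{-3}^4\ne0. \]
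The reduction of $o$ modulo $2$ is killed by $b$, so it equals $b\mu$ for some $\mu\in\HH^3(Z^\bullet)$ of weight one. Let $\tilde b$ be the boundary map of $0\to W/4\to W/8\to W/2\to0$, which reduces to $b$, and let $\iota$ be induced by $2:W/2\to W/4$. Then
\[ o=\tilde b\mu+\iota\mu' \]
for some $\mu'\in\HH^4(Z^\bullet)$ of weight one.

Now pass to $D^\bullet$. The coboundary of $w_0^{1/4}$ is $a^{1/4}z_{01}^{1/4}$, so $a^{1/4}\lambda_{-2}=0$ in $\HH^1(D^\bullet)$. Every monomial in (\ref{bases}) is divisible by $\lambda_{-2}$, so $a^{1/4}$ kills the images of $\mu$ and $\mu'$. As $\tilde b$ and $\iota$ commute with multiplication by $[a^{1/4}]$, this element kills the image of $o$. Thus $a^{1-c}\lambda_0$ has a $k$-lift in $T(D^\bullet)$, where $k=1$ in general and $k=2$ if $c\le3/4$.

The class $a^{1-c}\lambda_0$ is the boundary of $w_0/a^c$. The ring $D^n[a^{-1}]$ is the perfection of $\F_2[a^{\pm1},w_0,\ldots,w_n]$, so $D^\bullet[a^{-1}]$ is a perfected Amitsur complex and has cohomology only in degree zero. The middle term of the fibre sequence
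\[ \Tot\,\tau_{\le k}T(D^\bullet)\to\Tot\,\tau_{\le k}T(D^\bullet[a^{-1}])\to\Tot\,\tau_{\le k}T(D^\bullet[a^{-1}],D^\bullet) \]
is therefore connective, with $\pi_0=\HH^0(D^\bullet[a^{-1}])$. Our lift of $a^{1-c}\lambda_0$ lies in $\pi_{-1}$ of the left term, so it comes from $\pi_0$ of the right term. This gives a $k$-lift of a class which differs from $w_0/a^c$ by the image of an element of $\HH^0(D^\bullet[a^{-1}])$. Such an element has a $k$-lift too, and we subtract it.
\end{proof}

\section{Permanent cycles and the Kervaire invariant}\label{results}

In section \ref{twists} we prove that high Frobenius powers of suitable invariants are spherical. In section \ref{elements} we apply this to the $\beta$-elements.

\subsection{Frobenius powers of invariants}\label{twists}

To treat all powers $x^s$ at once, we make the exponent a variable. Let $A$ be the bigraded ring with
\[ A_{t,k}:=C(\Z_2,O_t)\cdot y^k\qquad(t\in\Z,\ k\ge0), \]
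where $C$ denotes continuous functions and $y$ is an indeterminate. We give $A_{t,k}$ the $u_1$-adic topology. By (\ref{six}), $gx/x$ lies in the pro-$2$ group $1+u_1^6O_0$, so it can be raised to any power $s\in\Z_2$. Let $\Gamma$ act on functions through their values, and on $y$ by
\[ gy:=\big(s\mapsto(gx/x)^s\big)\cdot y. \]
This is a continuous action because $g\mapsto gx/x$ is a continuous cocycle, and $y$ is invariant modulo $v^6$. The ring $A$ contains $O$ as the constant functions. For each $s\in\Z$, evaluation at $s$ together with $y\mapsto x^s$ defines an equivariant retraction
\[ \mathrm{ev}_s:A\longrightarrow O \]
which takes bidegree $(t,k)$ to weight $t+12sk$.

Let $A^\bullet$ be the cosimplicial ring of continuous homogeneous cochains of $\Gamma$ with values in $A$, formed in each bidegree separately. Define $O^\bullet\subseteq A^\bullet$ in the same way. Then $A^\bullet/v^j$ is the cochain complex of the discrete module $A/v^j$. Passing to colimits shows that $Q(A^\bullet)$ is the cochain complex of the discrete module $Q(A)$, and similarly for $O$. Put
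\[ Y_A^\bullet:=T\big((A^\bullet)^\pf[v^{-1}],(A^\bullet)^\pf\big), \]
and define $Y_O^\bullet$ likewise. Thus $\HH^i(\pi_0Y_A^\bullet)=\HH^i(\Gamma,Q(A))$. For any $\xi\in Q(A)$ and large $m$, the Frobenius power $\xi^{2^m}$ lies in $A[v^{-1}]/A\subseteq Q(A)$.

\begin{prop}\label{realise}
Let $\xi\in\HH^0(\Gamma,Q(A))$ be homogeneous, and assume that it has a $k$-lift in $Y_A^\bullet$ for every $k$. Then there is an $m_0$ such that $\mathrm{ev}_s(\xi^{2^m})$ is spherical for all $m\ge m_0$ and all $s\in\Z$.
\end{prop}

\begin{proof}
Let $\bar E$ be the fibre of $S^0\to E$. By the theorem of Hopkins and Ravenel, there is an $\ell$ such that $\bar E^{\wedge\ell}\wedge L_2S^0\to L_2S^0$ is null, see \cite[Chapter 8]{R2} and \cite[sections 3 and 4]{Ma}. The spectrum $\Tot_\ell(E^{\wedge(\bullet+1)}\wedge M)$ is the cofibre of $\bar E^{\wedge(\ell+1)}\wedge M\to M$. If a class in $E_*M$ lifts to it, then its boundary in $\pi_*(\bar E\wedge M)$ comes from $\pi_*(\bar E^{\wedge(\ell+1)}\wedge M)$ and hence is zero. So every class which lifts to $\Tot_\ell$ is spherical.

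Suppose that the proposition fails. Then there are an infinite set $I\subseteq\mathbb N$ and integers $s_m$ such that $\mathrm{ev}_{s_m}(\xi^{2^m})$ is not spherical for $m\in I$. Put $s_m:=0$ for $m\notin I$, and choose a non-principal ultrafilter $\U$ containing $I$.

The spectra $R^\bullet:=L_{K(2)}E^{\wedge(\bullet+1)}$ form a cosimplicial $E_\infty$-ring \cite{GH}, and $\pi_*R^\bullet$ is the ring of continuous cochains of $G$ with values in $E_*$ \cite{DH}. The homotopy of $L_{K(1)}R^\bullet$ is obtained by inverting $v_1$ and completing at $2$. Both are even and torsion free.

For any $E(2)$-local spectrum $X$, the cofibre of $X/2\to L_{K(1)}X/2$ is naturally $X\wedge M$. Moreover, $M$ is a colimit of $E(2)$-localised finite spectra of type two, so smashing with $M$ turns $K(2)$-equivalences into equivalences. Hence the cofibre of $R^\bullet/2\to L_{K(1)}R^\bullet/2$ is $E^{\wedge(\bullet+1)}\wedge M$.

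We apply Theorem \ref{comparison} with $J=\Delta\times[1]$ to the diagrams
\[ A^\bullet\to A^\bullet[v^{-1}]\qquad\mbox{and}\qquad R^\bullet\to L_{K(1)}R^\bullet. \]
For $\rho_m$ we take $\mathrm{ev}_{s_m}$ followed by inflation from $\Gamma$ to $G$, and for $\lambda$ the bidegree of $\xi$. Taking cofibres, we obtain a cosimplicial map
\[ Y_A^\bullet\longrightarrow\prod\nolimits_\U\Sigma^{-2t_m}E^{\wedge(\bullet+1)}\wedge M, \]
where $t_m$ is the weight of $\mathrm{ev}_{s_m}(\xi^{2^m})$. It sends $\xi\in\pi_0Y_A^0$ to the sequence of these classes.

An $\ell$-lift of $\xi$ gives a lift of $\xi$ to $\pi_0\Tot_\ell Y_A^\bullet$, because $\Tot_\ell\,\tau_{>\ell}Y_A^\bullet$ has homotopy only in positive degrees. Being a finite limit, $\Tot_\ell$ commutes with ultraproducts. Therefore the set of $m$ for which $\mathrm{ev}_{s_m}(\xi^{2^m})$ lifts to $\Tot_\ell$ belongs to $\U$. This set meets $I$, which is a contradiction.
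\end{proof}

\begin{theorem}\label{spherical}
a) Let $c\in\Z[1/2]$ with $0<c<9/2$. There is an $m_0$ such that $x^{s2^m}/v^{c2^m}$ is spherical for all $m\ge m_0$ and all $s\in\Z$.

b) Let $\xi\in O[v^{-1}]/O$ be an invariant of positive weight, and let $0<\epsilon\in\Z[1/2]$. Then $v^{\epsilon2^m}\xi^{2^m}$ is spherical for all sufficiently large $m$.
\end{theorem}

\begin{proof}
We first show:
\begin{quote}
$(*)$ If $\eta\in\HH^0(\Gamma,Q(A))$ has a $2$-lift in $Y_A^\bullet$, then $v^\epsilon\eta$ has a $k$-lift for every $k$ and every $0<\epsilon\in\Z[1/2]$.
\end{quote}
For $i\ge3$, the obstruction to extending an $(i-1)$-lift lies in $\HH^{i+1}(\pi_iY_A^\bullet)$. This group is almost zero by (\ref{filt}) and Proposition \ref{almost}. So the lift extends after multiplication by $[v^{\epsilon'}]$, for any $0<\epsilon'\in\Z[1/2]$. Choose $\epsilon'$ with $k\epsilon'\le\epsilon$, apply this for $i=3,\ldots,k$, and multiply by the remaining power of $v$. This proves $(*)$.

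Now let $f\in A$ be homogeneous and invariant modulo $v^j$. In terms of equivariant functions of $(g_0,\ldots,g_n)\in\Gamma^{n+1}$, the formulas
\[ a\mapsto v^j,\qquad w_i\mapsto g_if,\qquad z_{ik}\mapsto(g_if+g_kf)/v^j \]
define a map of cosimplicial rings $D^\bullet\to(A^\bullet)^\pf$. If $f\in O$, it lands in $(O^\bullet)^\pf$.

For a), take $f=y$ and $j=6$. The class $y/v^{9/2}$ is the image of $w_0/a^{3/4}$, so it has a $2$-lift by Proposition \ref{universal}. By $(*)$, the class $y/v^c$ has a $k$-lift for every $k$. Proposition \ref{realise} gives the assertion.

For b), write $\xi=f/v^j$ with $f\in O$ homogeneous, and let $t>0$ be the weight of $\xi$. Proposition \ref{universal}, with $c=1$, provides a $1$-lift of $\xi$ in $Y_O^\bullet$. After applying $e_t$, its obstruction lies in the weight $t$ part of $\HH^3(\pi_2Y_O^\bullet)$. The complex $\pi_2Y_O^\bullet$ is a graded extension of $Q(O^\bullet)$ by itself. By Proposition \ref{top}, multiplication by $[v^{\epsilon/4}]$ moves the obstruction into the image of $\HH^3(\Gamma,Q(O))_{t+\epsilon/4}$, and a second such multiplication kills it. Hence $v^{\epsilon/2}\xi$ has a $2$-lift. Map it to $Y_A^\bullet$ and conclude by $(*)$ and Proposition \ref{realise}.
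\end{proof}

\subsection{The Kervaire elements}\label{elements}

We say that a class in $\Ext^2[E]$ is {\em realised} if it is a permanent cycle in (\ref{ss}), represented by an element of $\pi_*L_2S^0$ which is killed by $2$.

\begin{theorem}\label{beta}
a) For every $\gamma<9/8$ there is an $n_0$ such that $\beta_{s2^n,j}$ is realised for all $n\ge n_0$, all odd $s\ge1$ and all $j\le\gamma2^n$ divisible by $4$.

b) For every $\gamma<3/2$ and every odd $s\ge1$ there is an $n_1$ such that $\beta_{s2^n,j}$ is realised for all $n\ge n_1$ and all $j\le\gamma2^n$ divisible by $4$.
\end{theorem}

\begin{proof}
Put $m:=n-2$. Choose a positive $c\in\Z[1/2]$ with $4\gamma\le c<9/2$ in case a), and with $4\gamma\le c<6$ in case b). Then $x^{s2^m}/v^{c2^m}$ is spherical for large $m$. In case a) this is Theorem \ref{spherical} a), and the bound on $m$ is independent of $s$. In case b) it is Theorem \ref{spherical} b), applied with $\epsilon=6-c$ to the invariant $x^s/v^6$ of weight $12s-6>0$.

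For large $m$, the number $c2^m$ is an integer divisible by $4$, and $j\le c2^m$. So $x^{s2^m}/v^j$ is obtained from $x^{s2^m}/v^{c2^m}$ by multiplication with a power of $v^4$. Now apply Proposition \ref{boundary}.
\end{proof}

From now on $n_0\ge2$ denotes a bound as in Theorem \ref{beta} a) for $\gamma=1$. Let $a_3$ be the modular form of weight three for $\Gamma_1(3)$ used in \cite{HN}.

\begin{theorem}\label{kervaire}
For every $n\ge n_0$ there is an element of order two in $\pi_{2^{n+2}-2}L_2S^0$ which is detected by $\beta_{2^n,2^n}$. Its f-invariant is represented by $a_3^{2^n}+a_3^{3\cdot2^{n-2}}$. For $n\ge6$ it does not lie in the image of $\pi_*S^0$.
\end{theorem}

\begin{proof}
The class $\beta_{2^n,2^n}$ is realised by Theorem \ref{beta} a), and it is non-zero in $\Ext^2[E]$ by section \ref{betas}. The only differential that could hit it is $d_2$, which vanishes because $\Ext^{i,t}[E]=0$ for odd $t$. So the element it detects has order exactly two. The f-invariant of $\beta_{2^n,2^n}$ is computed in \cite[section 4.2]{HN}.

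A preimage in $\pi_*S^0$ would have positive even dimension, and hence Adams-Novikov filtration at least two. By the injectivity of $\Ext^2[\BP]\to\Ext^2[E]$ it would be detected by $\beta_{2^n,2^n}$, and so it would have Kervaire invariant one. For $n\ge6$ this contradicts \cite[Theorem 1.1]{HHR}.
\end{proof}

In fact, elliptic homology imposes only boundedly many conditions on the f-invariant in any Kervaire dimension.

\begin{cor}
Let $k\ge3$. In the $\F_2$-vector space $\Ext^{2,2^k}[\BP]$, which has dimension $\lfloor k/2\rfloor+1$, the classes that become permanent cycles in (\ref{ss}) form a subspace of codimension at most $n_0+1$.
\end{cor}

\begin{proof}
By \cite{Sh}, see also \cite[section 4.2]{HN}, a basis consists of $\alpha_1\alpha_{2^{k-1}-1}$ and the $\beta_{s2^n,2^n}$ with $s$ odd and $(3s-1)2^{n+1}=2^k$. Each $n\ge0$ occurs at most once, and the classes with $n\ge n_0$ are realised by Theorem \ref{beta} a).
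\end{proof}

The proof in \cite{HHR} combines a detection theorem with the vanishing of a homotopy group. At height two these two properties exclude each other, for infinite groups as well as for finite ones.

\begin{cor}
Let $n\ge n_0$.

a) For every map of spectra $S^0\to X$, the image of $\beta_{2^n,2^n}$ is a permanent cycle in the $E$-based Adams spectral sequence of $X$.

b) If $H\subseteq G$ is a closed subgroup with $\pi_{2^{n+2}-2}E^{hH}=0$, then $\beta_{2^n,2^n}$ maps to zero in $\HH^2(H,E_{2^{n+2}})$.
\end{cor}

\begin{proof}
Part a) follows from Theorem \ref{kervaire} by naturality. For b), the spectral sequence (\ref{ss}) maps to the homotopy fixed point spectral sequence of $E^{hH}$ \cite{DH}. The element of Theorem \ref{kervaire} maps to zero, so the image of $\beta_{2^n,2^n}$ is a boundary. Since $E_*$ is even, no non-zero class on the $2$-line is a boundary.
\end{proof}

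\begin{remark}\label{three}
We do not know whether Kervaire elements exist in $\pi_*L_3S^0$ in all large dimensions. Theorem \ref{comparison} applies at every height. At height three, however, the stabiliser group modulo its centre has dimension eight, and the invariant $x/v^6$ is not available because its numerator involves $v_2^{-1}$.
\end{remark}

\end{document}
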